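\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\isom}{\simeq}
\DeclareMathOperator{\trdeg}{tr\,deg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Defining finite sets and constants in function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a function field over an arbitrary field $k$ of characteristic~$0$.
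Assume that $\trdeg(K/k)\ge 2$, or that $k(\sqrt{-1})$ has an extension of
even degree. We prove that one formula in the language of rings
parametrizes exactly the finite subsets of $K$, so that first-order logic
over $K$ is as strong as weak second-order logic. When $k$ is algebraic
over $\Q$, it follows that the theory of $K$ determines $K$ among all fields
of finite transcendence degree. We also prove that every field of finite
transcendence degree over $\Q$ is definable in every function field over it.
\end{abstract}

\maketitle

\section{Introduction}\label{S:introduction}

\subsection{Theorems for function fields}

Poonen \cite{Poo} showed that in infinite finitely generated fields one can
define the prime field, the field of constants, and algebraic dependence.
He asked whether the language of rings can express every reasonable property
of such fields, and in particular whether it distinguishes them up to
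isomorphism, as asked by Pop \cite{Pop}. His proofs, and those of
Dittmann and Pop \cite{DP}, rely on the arithmetic of global fields.
We show that for function fields of characteristic~$0$ this expressive power
requires almost nothing of the base field.

All fields in this paper have characteristic~$0$.
A \defi{function field} $K/k$ is a finitely generated extension with
$\trdeg(K/k)\ge1$ and with $k$ algebraically closed in $K$.
Elements of $k$ are \defi{constants}. Formulas are first-order formulas in the
language of rings: there is {\em no predicate for $k$}.
\defi{Definable} allows parameters unless we say otherwise.
A \defi{definable family} is the collection of sets defined by one formula
as a tuple of parameters runs over a definable set.

Call $K/k$ \defi{exceptional} if $\trdeg(K/k)=1$ and every finite extension of
$k(\sqrt{-1})$ has odd degree. Thus $\C(t)$ is exceptional, whereas
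$\Q^{\rm ab}(t)$, $\Q^{\rm solv}(t)$, $\Q_p(t)$, and all function fields in two
or more variables are not.

\begin{theorem}\label{T:finite}
Let $K$ be a nonexceptional function field over any field.
There is a formula $\phi(x,\vec p\,)$, without parameters, such that the sets
$\{x\in K: K\models\phi(x,\vec p\,)\}$, for $\vec p$ running over tuples in $K$,
are exactly the finite subsets of $K$.
\end{theorem}

\begin{theorem}\label{T:Z}
In a nonexceptional function field, the sets $\Z$ and $\Q$ and, for each $n$,
the set of $n$-tuples that are algebraically dependent over $\Q$
are definable without parameters.
\end{theorem}

The next two theorems include the exceptional case.

\begin{theorem}\label{T:constants}
Let $K/k$ be a function field with $\trdeg(k/\Q)<\infty$.
Then $k$ is definable in $K$, as is algebraic dependence of $n$-tuples over $k$.
No parameters are needed if $k$ is algebraic over $\Q$.
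If $K/k$ is nonexceptional, then every finitely generated $k$-subalgebra of $K$
and every divisorial valuation ring of $K/k$ is definable too.
\end{theorem}

\begin{theorem}\label{T:uniform}
There is a single formula that, with suitable parameters, defines $k$ in $K$
for every function field $K/k$ with $k$ algebraic over $\Q$.
\end{theorem}

\defi{Weak second-order logic} adds quantifiers over finite subsets
to first-order logic. We write $K\equiv L$ for elementary equivalence.

\begin{theorem}\label{T:weak}
Two nonexceptional function fields, over possibly different base fields, are
elementarily equivalent if and only if they have the same weak second-order
theory.
\end{theorem}

\begin{theorem}\label{T:Pop}
Let $K$ be a nonexceptional function field over a field $k\subseteq\Qbar$.
If $\trdeg(L/\Q)<\infty$ and $L\equiv K$, then $L\isom K$.
If $k$ is an arithmetically definable subset of a computable copy of $\Qbar$,
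then one sentence characterizes $K$ among all such $L$.
\end{theorem}

For example, every function field over $\Q^{\rm ab}$ is characterized by one
sentence in this sense.

\subsection{Questions about the remaining cases}

Two things are not achieved here. First, the proof of Theorem~\ref{T:finite}
needs a nonsquare constant, and so it gives nothing toward the decidability
problem for $\C(t)$. See \cite{Sca,DF} for recent work on that field.

\begin{question}
For which exceptional function fields do the finite subsets form a definable
family?
\end{question}

Second, apart from Theorem~\ref{T:uniform}, our formulas depend on $K$,
unlike those of \cite{Poo}.

\begin{question}
Can the parameters in Theorem~\ref{T:uniform} be removed?
\end{question}

\subsection{Structure of this paper}

Section~\ref{S:previous} reviews related results and the geometric facts we use.
The main obstacle is that $k$ need not be definable, so we work with a
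small subfield $k_0\subseteq k$ instead.
Section~\ref{S:sandwich} turns an infinite definable subset of $k_0$ into a
definable set between $k_0$ and $k$, and Section~\ref{S:infinite} produces such
a subset. Section~\ref{S:coding} uses these sets to define the maps
$z\mapsto z^{3^j}$, up to sign, on a norm-one torus, and then codes finite sets.
The theorems are deduced in Section~\ref{S:proofs}.
Section~\ref{S:negative} shows what fails for base fields of infinite
transcendence degree.

\section{Previous work}\label{S:previous}

R.~Robinson \cite{Rob} proved that $k(t)$ is undecidable when $k$ is formally
real. Rumely \cite{Rum} coded finite sequences in global fields.
For finitely generated $K$, Theorem~\ref{T:Z} follows from \cite{Poo,Rum}, and
Theorem~\ref{T:finite} follows from the bi-interpretability with $\Z$ proved by
Dittmann and Pop \cite{DP}. That proof uses higher-dimensional local-global
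principles. The only local-global input below concerns quadratic forms over
number fields.

Definability of $k$ in $K$ is also known when $k$ is large:
see Koenigsmann \cite{Koe} and Poonen and Pop \cite{PP}.
Like them, we use curves without nonconstant points to obtain sets of constants.

For {\em rings}, the link with weak second-order logic goes back to Bauval
\cite{Bau}, who treated polynomial rings. Dittmann, Fehm and Iden \cite{DFI}
treat finitely generated algebras with a predicate for the base, and remove the
predicate for several classes of base rings. In a ring, divisibility
codes finite sets. In a field this tool is not available.

\begin{lemma}\label{L:E0}
For every function field $K/k$ there is $g=x^3+Ax+B\in\Q[x]$, with $B\ne0$,
such that $E_0\colon y^2=g(x)$ is an elliptic curve without complex
multiplication and $E_0(K\kbar)=E_0(\kbar)$.
\end{lemma}

\begin{proof}
Consider curves with $j$-invariant $1/p$, for $p$ prime. They have no complex
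multiplication. They are pairwise nonisogenous over $\kbar$, because $p$ is the
only prime of potentially multiplicative reduction. Choose one that is not an
isogeny factor of the Albanese variety of $K\kbar/\kbar$.
\end{proof}

The following is a special case of Moret-Bailly's theorem
\cite[Theorem~1.8]{MB}, combined with the computation of the rank over the
rational function field in \cite{Den}.

\begin{theorem}\label{T:MB}
Let $C$ be a smooth projective connected curve over $\kbar$.
Let $y^2=g(x)=x^3+Ax+B$, with $B\neq0$, be an elliptic curve over $\Q$ without
complex multiplication. Let $u\colon C\to\PP^1$ be a nonconstant map that is
unramified over $0$, $\infty$ and the roots of $g$, and such that each fiber
has at most one ramification point, of index~$2$.
Then for some $\lambda\in\kbar^\times$ the elliptic curve
$g(\lambda u)y^2=g(x)$ has rank~$1$ over $\kbar(C)$.
\end{theorem}

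We also use the theorem of de Franchis and Severi: a curve over $\kbar$
dominates only finitely many curves of genus at least~$2$, up to isomorphism.
The same is then true of a smooth projective variety of any dimension,
by restriction to a fixed smooth complete intersection curve.

\section{Defining enough constants}\label{S:sandwich}

For a field $F$ and $\alpha\in F^\times$, let $N_\alpha(F)$ be the group of
nonzero elements $u^2-\alpha v^2$ with $u,v\in F$. Put
\[
  N_{\alpha,\beta}(F):=N_\alpha(F)\,N_\beta(F)\,N_{\alpha\beta}(F).
\]
We will often use the following fact: if $\alpha$ is a unit for a discrete
valuation on $F$ and its residue is not a square, then every element of
$N_\alpha(F)$ has even valuation.

\begin{definition}
A field is \defi{small} if it is algebraic over $\Q$, or if it has transcendence
degree~$1$ over a field $F\subseteq\Qbar$ all of whose finite extensions have
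odd degree.
\end{definition}

\begin{lemma}\label{L:quintic}
For every function field $\widetilde K/\kbar$ there is a quintic $f\in\Q[X]$
such that $f(x+s)f(x+s')$ is a nonsquare in $\widetilde K$ whenever
$x\in\widetilde K-\kbar$ and $s,s'$ are distinct elements of $\kbar$.
\end{lemma}

\begin{proof}
Up to isomorphism, only finitely many hyperelliptic curves of genus at least~$2$
have function fields embedding in $\widetilde K$ over $\kbar$.
The branch set of such a curve is unique up to a M\"obius transformation.
So the cross-ratios of their branch points form a finite set.
Choose $r_1,\dots,r_5\in\Q$ with no cross-ratio in this set and with the twenty
differences $r_i-r_j$ ($i\ne j$) distinct. Let $f=\prod(X-r_i)$.

For $s\ne s'$, the polynomials $f(X+s)$ and $f(X+s')$ share at most one root.
So $Y^2=f(X+s)f(X+s')$ has geometric genus $3$ or $4$, and at least four of the
$r_i-s$ are branch points. Its function field therefore does not embed in
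$\widetilde K$.
\end{proof}

\begin{proposition}\label{P:sandwich}
Let $K/k$ be a function field, let $k_0\subseteq k$ be a small subfield, and let
$S\subseteq k_0$ be an infinite set that is definable in $K$.
Then there is a definable set $D$ with $k_0\subseteq D\subseteq k$.
Apart from parameters, the formula for $D$ depends only on the formula for $S$.
\end{proposition}

\begin{proof}
Let $X$ be a smooth projective model of $K/k$. The variety $X_{\kbar}$ has only
finitely many connected \'etale covers of degree at most~$2$. Let $\widetilde K$
be the compositum of their function fields, and choose $f$ by
Lemma~\ref{L:quintic}. Then
\[
  D_1:=\{x\in K: f(x+s)f(x+s')\text{ is a square in $K$ for some }
        s\ne s'\text{ in }S\}
\]
is contained in $k$. If $k_0\subseteq D_1$, take $D=D_1$.

Otherwise fix $b\in k_0-D_1$. The elements $f(b+s)$, for $s\in S$, are nonzero
and lie in distinct square classes of $k$. They form a definable set
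$\Sigma\subseteq k_0^\times$. Let $D_2$ be the set of $x\in K$ such that
for all $\alpha,\beta\in\Sigma$, at least one of
\begin{equation}\label{E:three}
  f(x)f(x+1),\qquad f(x)f(x+2),\qquad f(x+1)f(x+2)
\end{equation}
lies in $N_{\alpha,\beta}(K)\cup\{0\}$.
Proposition~\ref{P:norms} gives $k_0\subseteq D_2$.

Suppose $x\in K-k$. If the divisor on $X$ of an element in \eqref{E:three} were
divisible by~$2$, that element would be a square in $\widetilde K$, contrary to
the choice of $f$. So each of the three has odd order along some prime divisor.
The residue fields of these three divisors are finitely generated over $k$.
Hence only finitely many square classes of $k$ become trivial in at least one of
them. Since $\Sigma$ meets infinitely many square classes, there are
$\alpha,\beta\in\Sigma$ such that $\alpha$, $\beta$ and $\alpha\beta$ are
nonsquares in all three residue fields. Elements of $N_{\alpha,\beta}(K)$ have
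even order along all three divisors, so $x\notin D_2$. Thus $D=D_2$ works.

An extra parameter can select between the formulas for $D_1$ and $D_2$.
\end{proof}

\section{Defining an infinite subset of a small field}\label{S:infinite}

\subsection{A preliminary extension}

\begin{lemma}\label{L:setup}
Every nonexceptional function field has a finite extension $K$ that is a
one-variable function field over a field $k$, with the following data.
\begin{enumerate}
\item An elliptic curve $E_0\colon y^2=g(x)$ as in Lemma~\ref{L:E0}.
The field $k$ contains $\sqrt{-1}$, a primitive cube root of unity $\omega$,
and the coordinates of the points of $E_0[3]$.
\item An element $t\in K$ of odd degree such that $g(t)y^2=g(x)$ has rank~$1$
over $K\kbar$.
\item A nonsquare $a\in k$ such that the algebraic closure $k_0$ of $\Q(a)$ in
$k$ is small.
\item A point $c\in E(k_0)$ of infinite order, where $E$ is the curve
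$ay^2=g(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\trdeg(K/k)\geq 2$, replace $k$ by an intermediate field that is
algebraically closed in $K$ and over which $K$ has transcendence degree~$1$.
The new field $k(\sqrt{-1})$ has a discrete valuation, and hence a quadratic
extension. So we may assume $\trdeg(K/k)=1$.

A Sylow $2$-subgroup of the absolute Galois group of $k(\sqrt{-1})$ is
nontrivial by hypothesis. It is torsion-free by the Artin--Schreier theorem, so
it is infinite. Therefore every finite extension of $k$ has an extension of even
degree. We now enlarge $k$ by finite extensions several times.

Choose $E_0$. A general pencil of large odd degree on the curve, with a general
coordinate on $\PP^1$, satisfies the hypotheses of Theorem~\ref{T:MB}.
So after enlarging $k$ we have (1) and (2).

Let $F=k\cap\Qbar$. Suppose that $F$ has an extension of even degree.
An element of order~$2$ in the Galois group of its normal closure gives a finite
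extension $F_1/F$ containing a nonsquare $a$. Replace $k$ by $kF_1$.
Since $k/F$ is regular, $a$ is a nonsquare in $kF_1$.
Suppose instead that $F$ has no extension of even degree. Then the same argument,
applied to $k$, lets us enlarge $k$ so that it contains a nonsquare $a$.
This $a$ is transcendental, as algebraic extensions of $F$ are quadratically
closed. In both cases (3) holds, and it persists under extensions of $k$ of odd
degree.

For $n\in\Z$, the cubic $g(x)-an^2$ has a root $x_n$ in an extension of $k$ of
degree $1$ or $3$. The torsion points of $E$ have the same $x$-coordinates as
those of $E_0$. These are algebraic, and by Northcott's theorem only finitely
many have degree below any given bound. If $a$ is transcendental, so is $x_1$.
If $a$ is algebraic, the $x_n$ take infinitely many values of bounded degree.
So some $(x_n,n)$ has infinite order. Adjoining $x_n$ gives (4).
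\end{proof}

In the rest of this section and in Section~\ref{S:coding},
we use the notation of Lemma~\ref{L:setup}.

\subsection{Multiples of a point}

We read off the values at one place of certain rational functions from their
classes modulo norms. The use of twists is due to Denef \cite{Den}, and the use
of a norm equation along multiples of points is modeled on Kim and Roush
\cite{KR}.

\begin{proposition}\label{P:infinite}
There is an infinite set $S\subseteq k_0$ that is definable in $K$.
\end{proposition}

\begin{proof}
Let $K_1=K(y_0)$, where $ay_0^2=g(t)$. Since $t$ has odd degree, $g(t)$ is not
a square in $K\kbar$, so this is a quadratic extension. Let $\sigma$ be its
involution, and put
\[
  P:=(t,y_0)\in E(K_1),\qquad M:=\{R\in E(K_1):\sigma R=-R\}.
\]
The point $P\in M$ is nonconstant, so it has infinite order.
By Lemma~\ref{L:setup}(2), $M$ has rank~$1$.

Let $S_0$ be the set of $c'\in E(K)=E(k)$ for which there is $R\in M-\{c'\}$ with
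\begin{equation}\label{E:elliptic}
  y(R-c')\in y(P-c)\,N_a(K_1).
\end{equation}
This set is definable, since elements of $K_1$ are pairs of elements of $K$.

We first show that $S_0$ is infinite. The functions $y(3Q)$ and
$\prod_{U\in E[3]}y(Q+U)$ of $Q\in E$ have the same divisor.
Comparing them at $Q=O$ gives
\[
  \frac{y(3Q)}{y(Q)}=\frac1{27}\prod_{U\in E[3]-\{O\}}\frac{y(Q+U)}{y(U)}.
\]
Each $U$ in the product is defined over $k(\sqrt a)$, and its conjugate is $-U$.
Also $27$ is a square in $k$, since $\sqrt{-1},\omega\in k$.
So $y(3Q)/y(Q)\in N_a(K_1)$ for every nonconstant $Q\in E(K_1)$.
Hence \eqref{E:elliptic} holds for $R=3^jP$ and $c'=3^jc$, for all $j\ge0$.

Next we show that $S_0\subseteq E(k_0)$. Since $\deg t$ is odd, $t-x(c)$ has a
zero $v$ whose order and residue degree are both odd. In particular, $a$ is a
nonsquare in the residue field. Since $y(c)\ne0$, the place $v$ splits in $K_1$,
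and at one of the two places $v_1$ above it, $P$ reduces to $c$.
The function $x-x(c)$ is a local parameter at $c$, so
\[
  v_1(y(P-c))=-3\,v(t-x(c)),
\]
which is odd. If \eqref{E:elliptic} holds, then $v_1(y(R-c'))$ is odd too.
So $R-c'$ reduces to a zero or pole of $y$, that is, to a point of $E[2]$.
There are integers $m\ne0$ and $n$ with $mR=nP$. Reduction at $v_1$ gives
$2mc'=2nc$. Thus $c'\in E(k)$ is algebraic over $k_0$, so $c'\in E(k_0)$.

Take $S:=x(S_0-\{O\})$.
\end{proof}

\section{Defining finite sets}\label{S:coding}

\subsection{The norm-one torus}

Let $C$ be the smooth projective curve with function field $K$.
Fix $\sqrt a\in\kbar$, and let $N$ be the norm from $K(\sqrt a)$ to $K$.
For a subfield $F\subseteq K$ containing $a$, let $T(F)$ be the group of elements
of norm~$1$ in $F(\sqrt a)$. Write $T=T(K)$. Statements about $T$ are statements
about pairs of elements of $K$. The map
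\[
  h(x):=\frac{x+\sqrt a}{x-\sqrt a}
\]
is a bijection $F\to T(F)-\{1\}$. Take $S$ and $D$ from
Propositions \ref{P:infinite} and~\ref{P:sandwich}, and put $S^*:=h(S)$ and
$D^*:=h(D)\cup\{1\}$. These sets are definable, $S^*$ is infinite, and
\[
  S^*\subseteq T(k_0)\subseteq D^*\subseteq T(k).
\]

We view elements of $T$ as rational functions on $C_{\kbar}$.
Call $z\in T$ \defi{odd} if its degree is odd.
For a suitable integer $e$, the element $\tau:=h(t+e)$ is odd and has only simple
zeros. Fix this $\tau$.

\begin{lemma}\label{L:parity}
For every $z\in T$, one of $z$ and $\tau z$ is odd.
\end{lemma}

\begin{proof}
Conjugation over $K$ acts on the places of $K(\sqrt a)/k(\sqrt a)$, preserves
their degrees, and negates the divisor of $z$. Choose one place from each orbit
of size~$2$. Summing over the chosen places,
\[
  \deg z=\sum_v|v(z)|\deg v\equiv\sum_v v(z)\deg v\pmod 2.
\]
So the degree modulo~$2$ is a homomorphism on $T$.
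\end{proof}

For $z\in T$, put $\delta(z):=(z-z^{-1})/\sqrt a\in K$.
Write $z\sim z'$ if $\delta(z')\in\delta(z)N_a(K)$.
This is a definable equivalence relation.

\begin{lemma}\label{L:cube}
We have $z\sim z^3$ for every $z\in T$.
\end{lemma}

\begin{proof}
We have $\delta(z^3)=\delta(z)(z^2+1+z^{-2})$ and
\[
  N(z^2-\omega)=(z^2-\omega)(z^{-2}-\omega)=-\omega\,(z^2+1+z^{-2}).
\]
Here $-\omega$ is a square in $k$, and $z^2\ne\omega$ because $N(\omega)\ne1$.
\end{proof}

\begin{remark}
In the coordinate $x$, cubing is a R\'edei function.
Lemma~\ref{L:cube} lets it play the part that Frobenius, which preserves
Artin--Schreier classes, plays in the work of Pheidas \cite{Phe}.
\end{remark}

For $z,z'\in T$ with $z$ nonconstant, let $\Gamma(z,z')\subseteq\G_m^2$ be the
closure of the image of the rational map $(z,z'^2)$ on $C_{\kbar}$.
It is an irreducible curve.

\begin{lemma}\label{L:evaluation}
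Let $z,z'\in T$ with $z$ odd, and let $s,s'\in T(k)$.
If $z/s\sim z'/s'$, then $(s,s'^2)\in\Gamma(z,z')$.
\end{lemma}

\begin{proof}
Write $z/s=h(x)$ with $x\in K$. Then $x$ has odd degree, so it has a pole $v$
whose order and residue degree are both odd. Thus $a$ is a nonsquare in the
residue field, and $v$ is inert in $K(\sqrt a)$.
The element $\delta(z/s)=4x/(x^2-a)$ has odd order at $v$, and hence so does
$\delta(z'/s')$. Since $v$ is inert, elements of $T$ are units at $v$.
So the order of $\delta(z'/s')$ is nonnegative, and therefore positive.
At a geometric point above $v$ we get $z/s=1$ and $(z'/s')^2=1$.
\end{proof}

\subsection{Defining powers}

For $w,z,z'\in T$, let $\Phi_w(z,z')$ be the condition
\[
  (\forall s\in S^*)\,(\exists s'\in D^*)\quad
  \tau/s\sim w/s'\ \text{ and }\ z/s\sim z'/s'.
\]

\begin{lemma}\label{L:Phi}\hfill
\begin{enumerate}
\item If $q$ is a power of $3$, then $\Phi_{\tau^q}(z,z^q)$ holds for all $z\in T$.
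\item If $z$ is odd and $\Phi_w(z,z')$ holds, then $\Gamma(z,z')=\Gamma(\tau,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $s'=s^q\in T(k_0)$ and apply Lemma~\ref{L:cube}.
For (2), Lemma~\ref{L:evaluation} shows that the two irreducible curves have a
common point with first coordinate $s$ for each of the infinitely many
$s\in S^*$.
\end{proof}

The finitely generated field $\Q(\sqrt a)$ has only finitely many roots of unity,
so some $\gamma\in h(\Z)$ has infinite order. Fix one, and define
\[
  W:=\{w\in T:\ \tau\sim w,\text{ and }\Phi_w(\gamma\tau,\gamma'w)
       \text{ holds for some }\gamma'\in D^*\}.
\]

\begin{lemma}\label{L:W}
We have $\{\tau^{3^j}:j\ge0\}\subseteq W\subseteq\{\pm\tau^n:n\in\Z\}$.
\end{lemma}

\begin{proof}
The first inclusion follows from Lemmas \ref{L:cube} and~\ref{L:Phi}(1), with
$\gamma'=\gamma^{3^j}$.

Let $w\in W$. By Lemma~\ref{L:Phi}(2), the curve $\Gamma(\tau,w)$ is stable under
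translation by $(\gamma,\gamma'^2)$. Its stabilizer is therefore infinite, so it
is a coset of a one-dimensional subtorus. Thus $\tau^mw^{2m'}$ is constant for
some integers $m,m'$ that are not both zero. We have $m'\ne0$ because $\tau$ is
nonconstant, and $2m'\mid m$ because $\tau$ has a simple zero.
So $w=b\tau^n$ with $b\in\kbar^\times$ and $n\in\Z$.
Finally, $\tau\sim w$ and Lemma~\ref{L:evaluation} give
$(1,1)\in\Gamma(\tau,w)$, so $b^2=1$.
\end{proof}

For $w\in W$, define
\[
  \Pi_w:=\{z'/z^2:\ z,z'\in T,\ \ \Phi_w(z,z')\text{ and }\Phi_w(\tau z,wz')\}.
\]
For $m\in\Z$, write $T^m$ for the set of $m$-th powers in $T$.

\begin{lemma}\label{L:Pi}
If $w=\pm\tau^n\in W$, then $\Pi_w\subseteq\pm T^{n-2}$.
If $q$ is a power of $3$, then $\Pi_{\tau^q}\supseteq T^{q-2}$.
\end{lemma}

\begin{proof}
Suppose that $\Phi_w(z,z')$ and $\Phi_w(\tau z,wz')$ hold.
The curve $\Gamma(\tau,w)$ is $Y=X^{2n}$. By Lemmas \ref{L:parity}
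and~\ref{L:Phi}(2), either $z'^2=z^{2n}$ or $(wz')^2=(\tau z)^{2n}$.
In both cases $z'=\pm z^n$. The second assertion follows from
Lemma~\ref{L:Phi}(1).
\end{proof}

\subsection{Coding by classes modulo powers}

The coding imitates G\"odel's use of the Chinese remainder theorem, with the
groups $T/T^m$ in place of $\Z/m\Z$. The next lemma makes decoding possible.

\begin{lemma}\label{L:rigid}
Let $g_C$ be the genus of $C$. Let $\xi\in K$ have degree $d\ge1$, and let
$\ell>2g_C+5d$. Let $\eta\in K$. If the divisor of $h(\eta+j)/h(\xi+j)$ on
$C_{\kbar}$ is divisible by $\ell$ for $j=0$ and for $j=1$, then $\eta=\xi$.
\end{lemma}

\begin{proof}
Since $\ell>d$, the divisor of $h(\xi)$ is not divisible by $\ell$.
So $\eta$ has degree $e\ge1$. Let $V$ be the four-element set
$\{\pm\sqrt a,\ \pm\sqrt a-1\}$. At every point of $\eta^{-1}(V)$ outside
$\xi^{-1}(V)$, the ramification index of $\eta$ is divisible by $\ell$. Hence
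\[
  \#\eta^{-1}(V)\le4d+4e/\ell\le4d+e.
\]
The Riemann--Hurwitz formula gives
\[
  2g_C-2\ge-2e+\bigl(4e-\#\eta^{-1}(V)\bigr)\ge e-4d.
\]
So $d+e<\ell$. The coefficients of the two divisors in the statement have
absolute value at most $d+e$, so both divisors are zero.

Thus $h(\eta+j)$ is a constant multiple of $h(\xi+j)$. This means that
$\eta=\mu_j(\xi)$ for a M\"obius transformation $\mu_j$ over $\kbar$ fixing the
two points $\pm\sqrt a-j$. Since $\xi$ is nonconstant, $\mu_0=\mu_1$.
This transformation fixes four points, so it is the identity.
\end{proof}

\begin{proposition}\label{P:coding}
The finite subsets of $K$ form a definable family.
\end{proposition}

\begin{proof}
The parameters of the family are $w_0\in W-\{\pm\tau\}$, elements
$\rho,A_0,A_1\in T$, and $u\in K$. Given these, put
\begin{align*}
  I&:=\{w\in W-\{\pm\tau,\pm\tau^3\}:\ w_0/\tau\in\Pi_w\text{ and }\rho\in\Pi_w\},\\
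  X_w&:=\{x\in K:\ A_j/h(x+u+j)\in\Pi_w\text{ for }j=0,1\}.
\end{align*}
Let $X$ be the union of those $X_w$, for $w\in I$, that have exactly one element.
The sets $X$ form a definable family.

Every $X$ is finite. Indeed, $w_0=\pm\tau^{n_0}$ with $n_0\ne1$, by
Lemma~\ref{L:W}. If $w=\pm\tau^n\in I$, then $\tau^{n_0-1}\in\pm T^{n-2}$ by
Lemma~\ref{L:Pi}. Taking orders at a simple zero of $\tau$ shows that $n-2$
divides $n_0-1$. So $I$ is finite.

Now let $x_1,\dots,x_r\in K$ be given, with $r\geq0$. Choose $u$ so that all
$\xi_i:=x_i+u$ are nonconstant. Choose $H$ with $H\ge2g_C+5\deg\xi_i$ for all $i$.
Successively choose powers $q_i\ge9$ of $3$, and put $m_i:=q_i-2$, so that
$q_i\equiv1$ modulo every prime other than $3$ that is at most $H$ or divides
$m_1\cdots m_{i-1}$. Then the $m_i$ are prime to $3$ and to each other, and all
their prime factors exceed $H$. Let $m=\prod m_i$.
Choose a power $q_0>1$ of $3$ with $q_0\equiv1\pmod m$.
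Choose integers $e_i$ with $e_i\equiv1\pmod{m_i}$ and $e_i\equiv0\pmod{m/m_i}$.
Set
\[
  w_0:=\tau^{q_0},\qquad\rho:=\tau^m,\qquad
  A_j:=\prod_{i=1}^r h(\xi_i+j)^{e_i}\quad(j=0,1).
\]
Then
\begin{equation}\label{E:CRT}
  A_j/h(\xi_i+j)\in T^{m_i}\qquad\text{for all $i$ and $j$.}
\end{equation}
By Lemmas \ref{L:W} and~\ref{L:Pi}, the element $w=\tau^{q_i}$ lies in $I$, and
$x_i\in X_w$.

Conversely, let $w=\pm\tau^n\in I$. Since $\rho\in\Pi_w$, the integer $n-2$
divides $m$. It is not $\pm1$, so it shares a prime factor $\ell>H$ with some
$m_i$. If $x\in X_w$, then Lemma~\ref{L:Pi} and \eqref{E:CRT} show that the divisor
of $h(x+u+j)/h(\xi_i+j)$ is divisible by $\ell$ for $j=0,1$.
Lemma~\ref{L:rigid} gives $x=x_i$. So $X_w\subseteq\{x_i\}$.

It follows that $X=\{x_1,\dots,x_r\}$.
\end{proof}

\section{Proofs of theorems}\label{S:proofs}

\begin{proof}[Proof of Theorem~\ref{T:finite}]
By Lemma~\ref{L:setup} and Proposition~\ref{P:coding}, the finite subsets of some
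finite extension of $K$ form a definable family. Use a basis to interpret this
extension in $K$, and intersect each member of the family with $K$.
We obtain a formula $\theta(x,\vec p,\vec b\,)$ and a tuple $\vec b_0$ such that
the sets defined by $\theta(x,\vec p,\vec b_0)$, as $\vec p$ varies, are exactly
the finite subsets of $K$.

Call a tuple $\vec b$ \defi{adequate} if its family contains the empty set and is
closed under adjoining one element. This is a first-order condition.
The family of an adequate tuple contains all finite sets, and $\vec b_0$ is
adequate. So a set is finite if and only if it is in the family of every adequate
tuple. Let $\phi(x,\vec p,\vec b\,)$ say that $\theta(x,\vec p,\vec b\,)$ holds and
that the set defined by $(\vec p,\vec b\,)$ is in the family of every adequate
tuple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Z}]
Let $L$ be any field in which $\phi$ defines exactly the finite sets.
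An element $x$ lies in $\N$ if and only if some finite set contains $0$ and
contains $y+1$ for each of its elements $y\ne x$.
This defines $\N$, and hence $\Z$ and $\Q$.

The finite subsets of $L^2$ are the sets
\[
  \{(x,y)\in X_1\times X_2:\ x+\lambda y\in X_3\}
\]
with $X_1,X_2,X_3$ finite and $\lambda\in L$, because $\lambda$ can be chosen to
make $x+\lambda y$ injective on $X_1\times X_2$.
So we can quantify over finite sequences. Using sequences of partial sums and
products, we can define their sums and products. A polynomial in $n$ variables is
given by finite sequences of coefficients and exponents, so its value at a point
of $L^n$ is definable. This defines algebraic dependence over $\Q$.
All these formulas depend only on $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:constants}]
Suppose that $K/k$ is nonexceptional. Use a transcendence basis of $k/\Q$ as
parameters. Then Theorem~\ref{T:Z} defines algebraic dependence over $k$, and in
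particular it defines $k$. Evaluating polynomials with coefficients in $k$
defines each ring $k[x_1,\dots,x_n]$. A divisorial valuation ring is the
localization of such a ring at a finitely generated prime ideal, so it is
definable too.

Suppose that $K/k$ is exceptional. Then every element of $k(\sqrt{-1})$ is a
square. Choose $f$ by Lemma~\ref{L:quintic} for $K\kbar$. Then $k$ is the set of
$x\in K$ such that $f(x)f(x+1)$ is a square in $K(\sqrt{-1})$.
Any two elements of $K$ are algebraically dependent over $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:uniform}]
Choose $g$ by Lemma~\ref{L:E0}. Since $E_0$ has only finitely many torsion points
of degree at most~$2$ over $\Q$, there is an integer $n$ such that $(n,1)$ has
infinite order on $g(n)y^2=g(x)$. Then
\[
  S:=\{x\in K: g(n)g(x)\text{ is a square}\}
\]
is an infinite subset of $k$. Its formula depends on $K$ only through parameters.
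Apply Proposition~\ref{P:sandwich} with $k_0=k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:weak}]
Suppose $K\equiv L$, and let $\phi_K$ and $\phi_L$ be given by
Theorem~\ref{T:finite}. In both fields, each formula defines a family that
contains the empty set and is closed under adjoining one element.
So all four families contain all finite sets.
In $K$, every member of the $\phi_K$-family is therefore in the $\phi_L$-family.
This is a first-order statement, so it holds in $L$.
Hence $\phi_K$ defines exactly the finite sets in both fields.
It translates each weak second-order sentence into a first-order sentence with
the same meaning in both. The converse is clear.
\end{proof}

\begin{lemma}\label{L:standard}
Let $K$ and $\phi$ be as in Theorem~\ref{T:finite}. There is a sentence $\sigma$,
true in $K$, such that $\phi$ defines exactly the finite sets in every field
$L\models\sigma$ with $\trdeg(L/\Q)<\infty$.
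\end{lemma}

\begin{proof}
Let $\N_L$ be the subset of $L$ given by the formula defining $\N$ in $K$.
Using the formulas for order, exponentiation and sequences in $K$,
let $\sigma$ say the following.
\begin{enumerate}
\item The $\phi$-family contains the empty set and is closed under adjoining one
element.
\item $\N_L$ is the nonnegative part of a discretely ordered subring of $L$.
\item Exponentiation is a function $\N_L^2\to\N_L$. It satisfies $x^0=1$ and
$x^{y+1}=x\cdot x^y$, and is nondecreasing in $y$ when $x\ge1$.
\item Each member of the $\phi$-family is the image of a coded function on
$\{i\in\N_L:i<n\}$ for some $n\in\N_L$.
\end{enumerate}
Suppose that $L\models\sigma$ and that $x_1\in\N_L-\N$.
Put $x_{i+1}=x_i^{x_i}$. By (2) and (3), $x_1$ exceeds every integer, and
$x_{i+1}$ exceeds $x_i^n$ for every $n\in\N$. In a nonzero integer polynomial in
the $x_i$, one monomial then dominates all the others. So the $x_i$ are
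algebraically independent. Thus $\trdeg(L/\Q)<\infty$ forces $\N_L=\N$, and the
result follows from (1) and (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Pop}]
Write $K=k(x_1,\dots,x_r,y)$, where the $x_i$ are algebraically independent and
$p(\vec x,y)=0$ for an absolutely irreducible polynomial $p$.
The coefficients of $p$ lie in a number field $\Q(\alpha)\subseteq k$.

Let $L$ be a field of finite transcendence degree satisfying the sentence
$\sigma$ of Lemma~\ref{L:standard}, and let $l=L\cap\Qbar$.
By the proof of Theorem~\ref{T:Z}, there is a formula $\chi(\alpha')$, independent
of $L$, saying that $\alpha'$ is conjugate to $\alpha$ and that
$L=l(\vec x\,',y')$ for some algebraically independent $x_1',\dots,x_r'$ and some
$y'$ satisfying the conjugate of $p$ under $\alpha\mapsto\alpha'$.

Suppose that $\chi(\alpha')$ holds, and that each nonzero one-variable polynomial
over $\Q(\alpha)$ has a root in $K$ if and only if its conjugate has a root in $L$.
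An algebraic extension is determined by the polynomials that have a root in it
\cite[Lemma~20.6.3]{FJ}. So $\alpha\mapsto\alpha'$ extends to an isomorphism
$k\to l$, and by $\chi$ this extends to an isomorphism $K\to L$.

If $L\equiv K$, then for each finite set of polynomials some $\alpha'$ satisfies
$\chi$ and the condition on those polynomials. There are only finitely many
candidates for $\alpha'$, so one of them works for all polynomials.
Hence $L\isom K$.

If $k$ is arithmetically definable, then so is the set of polynomials over
$\Q(\alpha)$ with a root in $k$. Since $\N$ and evaluation of polynomials are
definable, the condition on all polynomials is then a single formula in
$\alpha'$. Together with $\sigma$ and $\chi$, it gives the required sentence.
\end{proof}

\section{Negative results in infinite transcendence degree}\label{S:negative}

Theorems \ref{T:finite}, \ref{T:Z} and~\ref{T:weak} put no bound on the size of
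$k$. Two standard examples show that Theorems \ref{T:constants} and~\ref{T:Pop}
need some restriction.

\begin{proposition}
If $k=\Q(x_1,x_2,\dots)$, then $k$ is not definable in $k(t)$.
\end{proposition}

\begin{proof}
Any finite set of parameters lies in $\Q(t,x_1,\dots,x_{n-1})$ for some $n$.
The automorphism that sends $x_n$ to $x_n+t$ and fixes the other variables fixes
the parameters but does not preserve $k$.
\end{proof}

\begin{proposition}
There are nonexceptional function fields that are elementarily equivalent but not
isomorphic.
\end{proposition}

\begin{proof}
Let $k$ be a countable algebraically closed field of infinite transcendence
degree. Isomorphisms between finitely generated subfields of $k$ and of $\C$,
extended by fixing $s$ and $t$, form a back-and-forth system between $k(s,t)$ and
$\C(s,t)$. These two fields have different cardinalities.
\end{proof}

\appendix
\section{Products of norm groups}

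For number fields, the following is a consequence of an exercise of Serre and
Tate \cite[Exercise~5]{CF}. We include a proof.

\begin{proposition}\label{P:norms}
Let $k_0$ be a small field, and let $\alpha,\beta,c_0,c_1,c_2\in k_0^\times$.
Then $c_ic_j\in N_{\alpha,\beta}(k_0)$ for some $i\ne j$.
\end{proposition}

\begin{proof}
Suppose first that $k_0$ has transcendence degree~$1$ over a field
$F\subseteq\Qbar$ with no extensions of even degree. By Tsen's theorem, a
quaternion algebra over $k_0$ splits over $k_0\Qbar$. It therefore splits over an
extension of odd degree, and hence over $k_0$. So $N_\alpha(k_0)=k_0^\times$.

In the remaining case we may assume that $k_0$ is a number field, and that none
of $\alpha,\beta,\alpha\beta$ is a square. Let $k_1=k_0(\sqrt{\alpha\beta})$, and
let $V$ be the set of places of $k_0$ that split in $k_1$.
Hilbert symbols define a homomorphism
\[
  \epsilon\colon k_0^\times\to\{\pm1\},\qquad
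  \epsilon(c)=\prod_{v\in V}(\alpha,c)_v.
\]
Two of the $c_i$ have the same image, so it suffices to show that
$\ker\epsilon\subseteq N_{\alpha,\beta}(k_0)$.

Let $\epsilon(c)=1$. Above each $v\in V$ with $(\alpha,c)_v=-1$, choose one place
of $k_1$. We have chosen an even number of places, and $\alpha$ is a local
nonsquare at each. By the existence theorem for Hilbert symbols
\cite[71:19]{OM}, there is $y\in k_1^\times$ such that $(\alpha,y)_w=-1$ at exactly
these places $w$. Then $e:=c/N_{k_1/k_0}(y)$ satisfies $(\alpha,e)_v=1$ for all
$v\in V$.

Consider the quadratic form $\langle1,-\alpha,-e,e\beta\rangle$.
At $v\notin V$ it is isotropic, since its discriminant $\alpha\beta$ is not a
local square. At $v\in V$ it is the norm form of the split quaternion algebra
$(\alpha,e)$, so again it is isotropic. By the Hasse--Minkowski theorem it is
isotropic over $k_0$. As $\alpha$ and $\beta$ are nonsquares, this gives
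$e\in N_\alpha(k_0)N_\beta(k_0)$. Hence $c\in N_{\alpha,\beta}(k_0)$.
\end{proof}

\end{document}
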